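\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\oh}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\kbar}{\bar{k}}
\newcommand{\Kbar}{\bar{K}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\divv}{\operatorname{div}}
\newcommand{\ra}{\longrightarrow}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}

\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}

\begin{document}

\title[Lang's theorem in deterministic polynomial time]%
{Genus one curves and Lang's theorem\\in deterministic polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

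\begin{abstract}
We show how to find a rational point on a genus one curve of degree~$n$
in~$\PP^{n-1}$ over a finite field~$\F_q$, deterministically and in time
polynomial in $n$ and~$\log q$. We also obtain deterministic polynomial
time algorithms for finding points in any fixed family of homogeneous
spaces under connected algebraic groups, and for finding a non-trivial
zero of a cubic form in four or more variables. The results are
unconditional and hold in every characteristic. The main tool is an
$n$-descent which either finds a point on the curve or doubles the order
of a known group of rational points on its Jacobian.
\end{abstract}

\maketitle


\section{Introduction}

Let $k$ be a finite field with $q$ elements. By a theorem of
Lang~\cite{Lang}, every homogeneous space under a connected algebraic
group over~$k$ has a rational point. The first case that does not come
from a linear group is that of a curve of genus one, for instance a smooth
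plane cubic. This paper is about finding such a point, without random
choices and in time polynomial in~$\log q$. With random choices there is
no difficulty. On a plane cubic one tries random lines until one meets the
curve in a rational point; see \cite{CafureMatera} for general varieties
and~\cite{CohenMurray} for Lang's theorem in reductive groups.

The deterministic problem goes back to Schoof~\cite{Schoof}, who asked for
a point other than the origin on an elliptic curve. After work of Schinzel
and Ska\l ba \cite{SchinzelSkalba,Skalba}, his question was answered by
Shallue and van de Woestijne~\cite{SvdW}. Their algorithm starts from a
Weierstrass equation, and so from a curve on which one point is already
known. Van de Woestijne~\cite{vdW} also solved quadratic forms in three or
more variables, and diagonal forms of degree~$d$ in $d+1$ variables. There
are further constructions for curves of special shape~\cite{Ulas}, and
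parametrisations of cubics by cube roots when $q \equiv 2 \pmod 3$
\cite{Icart,CouveignesKammerer}. Kayal~\cite{Kayal} showed how to decide
whether a plane curve has a rational point, without producing one.
We know of no earlier deterministic polynomial time algorithm that finds a
first point on an arbitrary smooth plane cubic, or a zero of an arbitrary
cubic form in four variables.

There are two obstacles. The first is that we must choose a line, or a
fibre of some map, that contains a rational point. The Weil bound says
that many choices are good, but does not name one. The second is that the
point must then be extracted as a root of a polynomial. A recent
preprint~\cite{OpenAI} gives a deterministic polynomial time factoring
algorithm over prime fields, relying on a zero-free half-plane for Hecke
$L$-functions from a companion preprint. This would remove the second
obstacle, but it does not address the first. We deal with both, and use
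neither that work nor any form of the Riemann hypothesis for number
fields.

Our main result, Theorem~\ref{genusone}, is that \emph{a rational point on
a genus one normal curve $C \subset \PP^{n-1}$ over~$k$ can be found
deterministically, in time polynomial in $n$ and~$\log q$.} This covers
smooth plane cubics ($n=3$) and smooth intersections of two quadrics
($n=4$). The algorithm also converts $C$ to Weierstrass form, after which
\cite{SvdW} applies. In Theorem~\ref{applications} we obtain deterministic
algorithms, polynomial in~$\log q$, for Lang's theorem in any fixed family
of homogeneous spaces, for Chevalley's theorem on cubic forms, for points
in a fixed family of rational surfaces, and for divisors of degree one in
a fixed family of curves.

The idea is as follows. We view $C$ as an $n$-covering of its
Jacobian~$E$, in the sense of~\cite{CFOSS}, and keep track of a subgroup
$\Gamma \subset E(k)$, initially trivial. We divide the generators
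of~$\Gamma$ by~$n$. A linear equation in~$E[n]$ then tells us how to lift
a point of~$\Gamma$ to a rational point of~$C$, provided that the equation
has a solution. If it has none, the linear map in question is not
surjective. Its kernel is therefore large, and supplies a subgroup
of~$E(k)$ at least twice the size of~$\Gamma$. This can happen only
$O(\log q)$ times.

Repeated division is a familiar way to compute Sylow subgroups
of~$E(k)$, see~\cite{MMRV}, and division in Jacobians is also the basis
of~\cite{OpenAI}. To avoid factoring we replace Frobenius by a computable
automorphism that imitates it. This device is due to Ivanyos, Karpinski,
R\'onyai and Saxena~\cite{IKRS}.

We make no attempt to optimise exponents, and our algorithms are not meant
to compete with randomised ones in practice. The problem of finding a
rational point on an arbitrary curve of genus at least two is not solved
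here.


\section{Background and overview}\label{background}

Throughout, $k=\F_q$ has characteristic~$p$ and is given by an irreducible
polynomial over~$\F_p$. We write $F$ for the $q$-power Frobenius, acting
on points with coordinates in~$\kbar$. All algorithms are deterministic,
and time is measured in bit operations.

By a {\em $k$-set} we mean a finite reduced $k$-scheme~$Z$, which we
identify with the set $Z(\kbar)$. Its algebra $\oh(Z)$ consists of the
$F$-equivariant functions $Z \to \kbar$, and has dimension~$\#Z$. We
specify $Z$ by structure constants for~$\oh(Z)$. The {\em $k$-subsets}
of~$Z$ are the $F$-stable subsets, and are specified by idempotents. We do
not assume that the decomposition of~$\oh(Z)$ into fields is known.

The following operations need only linear algebra and repeated squaring.
A product of $k$-sets is given by a tensor product. The $k$-set underlying
a finite $k$-algebra~$B$ is obtained by factoring out the kernel of the
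$k$-linear map $b \mapsto b^{q^j}$, where $q^j \ge \dim B$. For
$b \in \oh(Z)$ we can solve $b^2c=b$. Then $bc$ is the characteristic
function of the subset where $b \ne 0$, and $c$ is inverse to~$b$ on this
subset. In particular a {\em zero divisor}, by which we mean a non-zero
non-unit, gives a non-empty proper $k$-subset.

Our varieties come with a finite list of affine charts. A $k$-morphism
from $Z$ to a variety is specified by a partition of~$Z$ into $k$-subsets,
together with coordinates in one chart for each part. If $Z$ is non-empty
and the morphism is constant, then its value is fixed by~$F$ and the
coordinates are scalars. So we have a $k$-rational point. This is how our
rational points will be produced.

We say that a function on $\kbar$-points has {\em cost} at most~$T$ if it
is computed by an algorithm with constants in~$k$ that takes at most~$T$
steps. Here a step is a field operation or a zero test in~$\kbar$, or a bit
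operation. Such a function can be applied to all points of a $k$-set~$Z$
at once. We run the algorithm in~$\oh(Z)$, and at each zero test split $Z$
according to the outcome. There are never more than $\#Z$ non-empty parts,
so the time taken is polynomial in $T$, $\#Z$ and~$\log q$. This is known
as dynamic evaluation~\cite{D5}, and we use it without further comment.
In particular we can find the $k$-subset on which two morphisms agree.
This gives us fibre products, the matrix of a map between $k$-sets (from
its graph), and the image of a morphism $Z \to V$ (as the quotient of~$Z$
by the relation $Z \times_V Z$).

\medskip

The argument has four steps.

The first step concerns a $k$-set on which a finite group $G$ acts simply
transitively. Each orbit of Frobenius is an orbit of a cyclic subgroup
of~$G$. In Section~\ref{cyclic} we compute some cyclic
subgroup~$\langle\sigma\rangle$ with an orbit defined over~$k$. This orbit
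may be a union of several Frobenius orbits, but that will not matter.

The second step is the doubling argument of the introduction, carried out
with $\sigma$ in place of Frobenius. It works for torsors under any
abelian variety, and occupies Section~\ref{doubling}.

In the third step we start from equations for $C \subset \PP^{n-1}$ and
compute the data needed in the second step, including the Jacobian and its
action on~$C$. This is done in Section~\ref{curves}.

The last step is a compactness argument. In Section~\ref{families} we
describe a class of fields, and show that any existence theorem for
rational points that is valid over all of them gives an algorithm over
finite fields. The applications are in Section~\ref{apps}.


\section{A Substitute for Frobenius}\label{cyclic}

Let $G$ be a finite group, given by its multiplication table. A
{\em $G$-torsor} is a non-empty $k$-set~$Y$ with a simply transitive right
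action of~$G$ that commutes with~$F$. The action is specified by the
matrices by which $G$ acts on~$\oh(Y)$, where $(g \cdot b)(y) = b(yg)$.

\begin{Proposition}\label{reduction}
  Given a $G$-torsor $Y$, we can find $\sigma \in G$ and a $k$-subset
  $Z \subset Y$ that is a single orbit of~$\langle\sigma\rangle$, in time
  polynomial in $\#G$ and~$\log q$.
\end{Proposition}

This is a variant of the results of~\cite{IKRS}, which build on work of
R\'onyai~\cite{Ronyai}. We give a complete proof of the form we need. It
uses three lemmas. In each of them $Z$ is a torsor under a finite
group~$H$, the prime $\ell \ne p$ divides~$\#H$, and the time taken is
polynomial in $\#H$ and~$\log q$.

\begin{Lemma}\label{shrink}
  Given a zero divisor in $\oh(Z)$, we can find a proper subgroup
  $H' \subset H$ and a $k$-subset of~$Z$ that is an orbit of~$H'$.
\end{Lemma}

\begin{proof}
  We start with a non-empty proper $k$-subset~$W$. As long as there is
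  $h \in H$ with $\emptyset \ne W \cap Wh \ne W$, we replace $W$ by
  $W \cap Wh$. When this stops, each translate of~$W$ is equal to~$W$ or
  disjoint from it. Let $H'$ be the stabiliser of~$W$. If $z$ and~$zh$
  both lie in~$W$, then $zh \in W \cap Wh$, and so $h \in H'$. Thus $W$ is
  an orbit of~$H'$, and $\#H' = \#W < \#H$.
\end{proof}

The next lemma is the Pohlig--Hellman algorithm~\cite{PH}, run without a
non-residue as in~\cite{vdW}.

\begin{Lemma}\label{dlog}
  Given $t_1,t_2 \in \oh(Z)^\times$ of $\ell$-power order that generate a
  non-cyclic group, we can find a zero divisor in~$\oh(Z)$.
\end{Lemma}

\begin{proof}
  The orders are less than $q^{\#H}$, so we can find them by taking
  $\ell$th powers. Say $t_1$ has order~$\ell^c$, and $t_2^{\ell^c}=1$. Put
  $\omega = t_1^{\ell^{c-1}}$. Then $\omega - 1 \ne 0$, and we may assume
  it is a unit. So every value of~$\omega$ is a primitive $\ell$th root of
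  unity.

  Suppose that for some $1 \le j \le c$ we have an integer~$e$ such that
  $b = t_2t_1^{-e}$ satisfies $b^{\ell^j}=1$. For $j=c$ we take $e=0$.
  Then
  \[ \prod_{i=0}^{\ell-1} \bigl(b^{\ell^{j-1}} - \omega^i\bigr) = 0 , \]
  so some factor is not a unit. If it is non-zero we are done. Otherwise
  $b^{\ell^{j-1}} = \omega^i$, and we continue with $j-1$ and
  $e + i\ell^{c-j}$ in place of $j$ and~$e$. We cannot reach $j=0$, since
  $t_2$ is not a power of~$t_1$.
\end{proof}

If $\langle t_1,t_2\rangle$ is cyclic, the same procedure stops within the
same time bound. So we may try it without knowing which case we are in.

\begin{Lemma}\label{resolvent}
  Let $\zeta \in \oh(Z)$ be a function whose values are primitive
  $\ell$th roots of unity. Let $V \subset H$ be a subgroup fixing~$\zeta$,
  and $\chi : V \to \Z/\ell\Z$ a homomorphism. Then we can find either a
  zero divisor, or a unit $t$ of $\ell$-power order such that
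  \[ v \cdot t = \zeta^{\chi(v)} t \qquad \text{for all $v \in V$.} \]
\end{Lemma}

\begin{proof}
  The equations $v \cdot b = \zeta^{\chi(v)} b$ are $k$-linear in~$b$.
  They have a non-zero solution over~$\kbar$: fix $z \in Z$, put
  $b(zv) = \zeta(z)^{\chi(v)}$ for $v \in V$, and put $b=0$ outside~$zV$.
  So we can find a non-zero solution $b \in \oh(Z)$, and we may assume it
  is a unit.

  For each $z \in Z$ we have $Fz = zh$ for some $h \in H$, and therefore
  $F^{\#H}z = z$. Hence the order of~$b$ divides $q^{\#H}-1$. Write this
  number as $\ell^a u$ with $\ell \nmid u$, and let $w$ be the least
  positive multiple of~$u$ with $w \equiv 1 \pmod \ell$. We take $t=b^w$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{reduction}]
  Suppose first that $p \le \#G$. Berlekamp's algorithm \cite{Berlekamp}
  factors polynomials over~$k$ in time polynomial in $p$, the degree
  and~$\log q$. Applying it to the minimal polynomials of a basis for
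  $\{b \in \oh(Y) : b^q=b\}$, we split $Y$ into $F$-orbits. If
  $Fy = y\sigma$, then the $F$-orbit of~$y$ is $y\langle\sigma\rangle$. We
  recover $\langle\sigma\rangle$ as the stabiliser of this orbit.

  Now suppose $p > \#G > 1$. Let $N$ be the product of the primes
  dividing~$\#G$, and let $U$ be the $k$-set of primitive $N$th roots of
  unity. Then $Y \times U$ is a torsor under $G \times (\Z/N\Z)^\times$.
  We maintain a subgroup $H$ of this group and a $k$-subset
  $Z \subset Y \times U$ that is an orbit of~$H$, starting with the whole
  group. For each prime $\ell \mid N$, let $\zeta_\ell \in \oh(Z)$ be the
  $(N/\ell)$th power of the coordinate on~$U$. The group $H$ acts on the
  powers of~$\zeta_\ell$ through $(\Z/\ell\Z)^\times$, so every
  $\ell$-subgroup of~$H$ fixes~$\zeta_\ell$. We claim that in each of the
  following two cases we can find a zero divisor in~$\oh(Z)$. In proving
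  this we may assume that Lemma~\ref{resolvent} always returns a unit.

  The first case is that $H$ is not abelian. Its commutator subgroup lies
  in $G \times \{1\}$, and so contains an element~$v$ of prime order
  $\ell \mid N$. Lemma~\ref{resolvent} gives a unit~$t$ of $\ell$-power
  order with $v \cdot t = \zeta_\ell t \ne t$. Suppose that
  $\langle t, h \cdot t\rangle$ were cyclic for all $h \in H$. Since $t$
  and $h \cdot t$ have the same order, $H$ would preserve
  $\langle t \rangle$. The automorphism group of a cyclic group is
  abelian, so $v$ would fix~$t$, which it does not. Hence
  Lemma~\ref{dlog} applies to $t$ and $h \cdot t$ for some~$h$.

  The second case is that $H$ is abelian and contains a subgroup
  $V \cong (\Z/\ell\Z)^2$ with $\ell \mid N$. We apply
  Lemma~\ref{resolvent} to the two projections
  $\chi_1,\chi_2 : V \to \Z/\ell\Z$, and obtain units $t_1$ and~$t_2$.
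  Neither $\chi_i$ is a multiple of the other, so neither $t_i$ is a power
  of the other. The $\ell$-group $\langle t_1,t_2\rangle$ is therefore not
  cyclic, and again Lemma~\ref{dlog} applies.

  In either case Lemma~\ref{shrink} replaces $H$ by a proper subgroup. We
  repeat this until neither case occurs. The image of~$H$ in~$G$ is then
  abelian with cyclic Sylow subgroups, and so is cyclic. The image of~$Z$
  in~$Y$ is the required orbit.
\end{proof}


\section{Finding a Point on an Abelian Torsor}\label{doubling}

Let $A$ be an abelian variety of dimension $g \ge 1$ over~$k$, and let $X$
be a torsor under~$A$. We write the action as $(x,Q) \mapsto x+Q$. Let
$n \ge 1$, and put $M = A[n](\kbar)$. We allow $p$ to divide~$n$. In any
case multiplication by~$n$ is surjective on~$A(\kbar)$, and we regard its
fibres over $k$-points as $k$-sets.

\begin{Theorem}\label{abelian}
  Suppose we are given the origin of~$A$ and the following data.
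  \begin{enumerate}
    \item A $k$-set $\Phi \subset X$ that is an orbit of~$M$.
    \item Algorithms of cost at most~$T$ for addition and negation on~$A$,
          for the action of~$A$ on~$X$, and for testing equality of points
          on $A$ and on~$X$.
    \item An algorithm that, given $P \in A(k)$, computes the $k$-set
          $[n]^{-1}(P) \subset A$ in time at most~$T$.
  \end{enumerate}
  Then we can find a point of~$X(k)$ in time polynomial in $T$, $n^{g^2}$
  and~$\log q$.
\end{Theorem}

If $n=1$ then $\Phi$ is a rational point, so we assume $n \ge 2$. By a
{\em basis} for a subgroup $\Gamma \subset A(k)$ we mean a list of points
$P_1,\ldots,P_s$, together with their orders $e_1,\ldots,e_s$, such that
$\Gamma = \bigoplus_i \langle P_i\rangle$ and
$1 < e_1 \mid e_2 \mid \cdots \mid e_s$. If $\ell$ is a prime
dividing~$e_1$ then $\ell^s = \#\Gamma[\ell] \le \ell^{2g}$. So we always
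have $s \le 2g$.

The theorem rests on the following result.

\begin{Proposition}\label{round}
  Given the data of Theorem~\ref{abelian} and a basis for a subgroup
  $\Gamma \subset A(k)$, we can find either a point of~$X(k)$, or a basis
  for a subgroup $\Gamma' \subset A(k)$ with $\#\Gamma' \ge 2\,\#\Gamma$.
  The time taken is polynomial in $T$, $n^{g^2}$ and~$\log q$.
\end{Proposition}

To deduce Theorem~\ref{abelian}, we start with $\Gamma = 0$ and apply the
proposition repeatedly. Since $\#A(k) \le (\sqrt q+1)^{2g}$, the second
alternative occurs at most $2g\log_2(\sqrt q+1)$ times.

We prove Proposition~\ref{round} in three lemmas, after setting up some
notation. Write $n = n'p^a$ with $p \nmid n'$. Then $M$ is isomorphic to
\[ M_0 = (\Z/n'\Z)^{2g} \times (\Z/p^a\Z)^r \]
for some $0 \le r \le g$, and we can determine $M_0$ from~$\#M$. By
recording the images of $2g$ generators, we view the set $\Isom(M_0,M)$ of
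group isomorphisms as a $k$-subset of~$M^{2g}$. We form the $k$-set
\[ Y = \Isom(M_0,M) \times \Phi \times
       [n]^{-1}(P_1) \times \cdots \times [n]^{-1}(P_s) , \]
and write its points as $y = (\iota,x,Q_1,\ldots,Q_s)$. The group
$G = \Aut(M_0) \ltimes M_0^{s+1}$ acts on~$Y$ by
\[ y \cdot (\alpha,m_0,\ldots,m_s)
     = \bigl(\iota\circ\alpha,\; x+\iota(m_0),\; Q_1+\iota(m_1),\;
             \ldots,\; Q_s+\iota(m_s)\bigr). \]
This action is simply transitive and commutes with~$F$, and
$\#G \le n^{10g^2}$. So Proposition~\ref{reduction} gives an element
\[ \sigma = (\alpha,m_0,m_1,\ldots,m_s) \in G \]
and a $k$-subset $Z \subset Y$ that is an orbit of~$\langle\sigma\rangle$.

Let $L = \Z^s \times M_0$. For $\lambda = (a_1,\ldots,a_s,m) \in L$ we
define a $k$-morphism
\[ R_\lambda : Z \ra A, \qquad
   R_\lambda(y) = \sum_{i=1}^s a_iQ_i + \iota(m). \]
We also define a homomorphism
\[ \theta : L \ra M_0, \qquad
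   \theta(\lambda) = \sum_{i=1}^s a_im_i + \alpha(m) - m . \]
From the formula for the action we have
\begin{equation}\label{transform}
  R_\lambda(y\sigma) = R_\lambda(y) + \iota\bigl(\theta(\lambda)\bigr).
\end{equation}
If $\sigma$ happens to act on~$Z$ as Frobenius, then $\theta$ induces the
usual descent map $\Gamma \to H^1(k,M)$, and $m_0$ represents the class
of~$\Phi$. We only use~\eqref{transform}, which holds in every case.

\begin{Lemma}\label{success}
  If $\theta$ is surjective then we can find a point of~$X(k)$.
\end{Lemma}

\begin{proof}
  By searching through the elements of~$L$ with $0 \le a_i < n$, we find
  $\lambda$ with $\theta(\lambda) = -m_0$. Consider the $k$-morphism
  \[ Z \ra X, \qquad y \longmapsto x + R_\lambda(y). \]
  Replacing $y$ by~$y\sigma$ adds $\iota(m_0)$ to~$x$ and,
  by~\eqref{transform}, adds $-\iota(m_0)$ to~$R_\lambda(y)$. Since $Z$ is
  a single orbit of~$\langle\sigma\rangle$, the morphism is constant. Its
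  value is a point of~$X(k)$.
\end{proof}

Let $\Lambda$ be the kernel of~$\theta$. For $\lambda \in \Lambda$ the
morphism $R_\lambda$ is constant by~\eqref{transform}, and we identify it
with its value in~$A(k)$. We put
\[ \Gamma' = \{ R_\lambda : \lambda \in \Lambda \} \subset A(k). \]

\begin{Lemma}\label{growth}
  If $\theta$ is not surjective then $\#\Gamma' \ge 2\,\#\Gamma$.
\end{Lemma}

\begin{proof}
  Fix any $y \in Z$. The homomorphism $\lambda \mapsto R_\lambda(y)$ maps
  $L$ onto $[n]^{-1}(\Gamma)$, a subgroup of~$A(\kbar)$ of order
  $\#M \cdot \#\Gamma$. It maps $\Lambda$ onto~$\Gamma'$. So the index
  of~$\Gamma'$ in $[n]^{-1}(\Gamma)$ is at most
  \[ [L:\Lambda] = \#\theta(L) \le \tfrac12 \, \#M . \qedhere \]
\end{proof}

\begin{Lemma}\label{newbasis}
  We can compute a basis for~$\Gamma'$.
\end{Lemma}

\begin{proof}
  At each point of~$Z$ we have $e_iQ_i \in M$. Splitting $Z$ according to
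  the values of $\iota^{-1}(e_iQ_i)$, we find $c_1,\ldots,c_s \in M_0$
  such that the equations $e_iQ_i = \iota(c_i)$ hold simultaneously at
  some $y \in Z$. Let $L_0 \subset L$ be generated by the elements
  $(e_i\varepsilon_i,-c_i)$, where $\varepsilon_1,\ldots,\varepsilon_s$ is
  the standard basis of~$\Z^s$.

  We claim that $L_0$ is the kernel of $\lambda \mapsto R_\lambda(y)$. It
  is clearly contained in the kernel. Conversely, if $R_\lambda(y)=0$ then
  multiplying by~$n$ gives $\sum a_iP_i = 0$, so each $a_i$ is divisible
  by~$e_i$. After subtracting an element of~$L_0$ we have
  $\lambda = (0,m)$ with $\iota(m)=0$, and so $\lambda = 0$.

  It follows that $\lambda \mapsto R_\lambda$ induces an isomorphism
  $\Lambda/(\Lambda \cap L_0) \cong \Gamma'$. Hermite and Smith normal
  forms of integer matrices can be computed in polynomial time~\cite{KB}.
  So we can find elements of~$\Lambda$ that give a basis for this
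  quotient, together with their orders. We then evaluate the corresponding
  points~$R_\lambda$ by doubling and adding.
\end{proof}

The $k$-sets and finite groups that we had to write down have size
polynomial in~$n^{g^2}$, and the integers~$e_i$ are at most~$\#A(k)$. So
the time taken is as stated. This proves Proposition~\ref{round}, and with
it Theorem~\ref{abelian}.


\section{Finding a Point on $C$ in $\PP^{n-1}$}\label{curves}

Let $n \ge 3$. A {\em genus one normal curve} $C \subset \PP^{n-1}$ is a
smooth geometrically connected curve of genus one and degree~$n$ that is
not contained in a hyperplane. Such a curve is projectively normal. Its
homogeneous ideal is generated by one cubic if $n=3$, and by $n(n-3)/2$
quadrics if $n \ge 4$; see~\cite{Mumford}. We take these equations as our
input.

\begin{Theorem}\label{genusone}
  There is a deterministic algorithm that, given a finite field $k=\F_q$
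  and a genus one normal curve $C \subset \PP^{n-1}$ over~$k$, finds a
  point of~$C(k)$ and a $k$-isomorphism from $C$ to a curve in Weierstrass
  form. It runs in time polynomial in $n$ and~$\log q$.
\end{Theorem}

We must supply the data of Theorem~\ref{abelian}, without knowing any
point of~$C$. In this section `we can compute' means in time polynomial
in~$n$, in~$\log q$, and in the size of any $k$-set that is given.

Let $E$ be the Jacobian of~$C$, with origin~$O$, and let
\[ d : C \times C \ra E, \qquad (u,v) \longmapsto [u-v] \]
be the difference map. We put $S_m = H^0(C,\oh(m))$. By projective
normality this is the space of forms of degree~$m$ in the coordinates
$x_1,\ldots,x_n$, modulo the ideal of~$C$. So for $m \le 7$ we can compute
these spaces and the multiplication maps between them. As
in~\cite{KhuriMakdisi}, we handle divisors by linear algebra, using the
base point free pencil trick.

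\begin{Lemma}\label{pencil}
  Let $V$ be a non-zero subspace of~$S_a$, and let $B \subset C$ be its
  scheme of common zeros. If $m > 2a$ then restriction to~$B$ gives an
  isomorphism
  \[ S_m / V S_{m-a} \cong H^0(B,\oh(m)). \]
  The same holds over~$\kbar$.
\end{Lemma}

\begin{proof}
  We may work over~$\kbar$. Then two suitable elements of~$V$ generate
  $\oh(a)(-B)$, and they give an exact sequence
  \[ 0 \ra \oh(m-2a)(B) \ra \oh(m-a)^2 \ra \oh(m)(-B) \ra 0 . \]
  The first and last terms have positive degree, so their $H^1$ vanishes.
  The first vanishing gives $VS_{m-a} = H^0(C,\oh(m)(-B))$. The second
  shows that restriction to~$B$ is surjective.
\end{proof}

\begin{Lemma}\label{jacobian}
  We can compute a Weierstrass equation for~$E$, together with algorithms
  of cost polynomial in~$n$ for the map~$d$ and for the action of $E$
  on~$C$.
\end{Lemma}

\begin{proof}
  The isomorphism $C \times C \to E \times C$ sending $(u,v)$ to
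  $(d(u,v),v)$ takes the diagonal~$\Delta$ to $\{O\} \times C$. Therefore
  \[ d^* : H^0(E,\oh(mO)) \ra H^0(C \times C,\oh(m\Delta)) \]
  is an isomorphism. Write $y_1,\ldots,y_n$ for the coordinates on the
  second factor, and put $w_{ij} = x_iy_j - x_jy_i$ for $i<j$. These are
  non-zero elements of $S_1 \otimes S_1$, and near each point of
  $C \times C$ one of them is a local equation for~$\Delta$. So
  $h \mapsto (hw_{ij}^m)_{i<j}$ identifies $H^0(C \times C,\oh(m\Delta))$
  with the space of tuples of elements $t_{ij} \in S_m \otimes S_m$
  satisfying
  \[ t_{ij} \, w_{12}^m = t_{12} \, w_{ij}^m \qquad \text{for all $i<j$.} \]
  We solve these linear equations for $m=2$ and~$3$, and so find functions
  $\xi,\eta$ on~$E$ such that $1,\xi$ and $1,\xi,\eta$ are bases for the
  two spaces. We then find the linear relation between
  $1,\xi,\eta,\xi^2,\xi\eta,\xi^3,\eta^2$ by multiplying by~$w_{12}^6$ and
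  working in $S_6 \otimes S_6$. After rescaling $\xi$ and~$\eta$ it is a
  Weierstrass equation; see \cite[Prop.~III.3.1]{Silverman}. If all the
  $w_{ij}$ vanish at $(u,v)$ then $d(u,v)=O$. Otherwise we evaluate $\xi$
  and~$\eta$ at $d(u,v)$ using a $w_{ij}$ that does not vanish.

  It remains to compute $u = v+Q$, given $v \in C(\kbar)$ and
  $Q \in E(\kbar)$. We may assume that $Q = (a,b)$ is not the origin. We
  view $\xi$ and~$\eta$ as functions on~$C$ by means of the isomorphism
  $d(\,\cdot\,,v)$. Let $V \subset S_3 \otimes \kbar$ be spanned by the
  sections
  \[ (\xi-a)\, w_{ij}(\,\cdot\,,v)^3 \qquad\text{and}\qquad
     (\eta-b)\, w_{ij}(\,\cdot\,,v)^3 , \]
  which we get by substituting $v$ in the tuples above. At any point other
  than~$v$ some $w_{ij}(\,\cdot\,,v)$ is non-zero, and $\xi-a$ and
  $\eta-b$ cut out the reduced point~$u$. At $v$ some
  $w_{ij}(\,\cdot\,,v)$ has a simple zero and $\eta$ has a triple pole, so
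  $v$ is not a common zero of~$V$. By Lemma~\ref{pencil}, the subspace
  $VS_4$ of $S_7 \otimes \kbar$ is the kernel of evaluation at~$u$. We
  compute a linear form~$\varphi$ with this kernel, and choose $j$ with
  $\varphi(x_j^7) \ne 0$. Then
  $u = (\varphi(x_1x_j^6) : \ldots : \varphi(x_nx_j^6))$.
\end{proof}

\begin{Lemma}\label{divide}
  Given $1 \le \nu \le n$, a $k$-set $Z$ and a $k$-morphism $P : Z \to E$,
  we can compute the $k$-set $\{(z,Q) \in Z \times E : \nu Q = P(z)\}$.
\end{Lemma}

\begin{proof}
  The recurrences for division polynomials \cite[Exercise~3.7]{Silverman}
  give $\xi \circ [\nu] = \phi(\xi)/\psi(\xi)$, where $\phi$ is monic of
  degree~$\nu^2$ and $\psi$ is non-zero of smaller degree. If $P(z) \ne O$
  then $\xi(Q)$ is a root of the monic polynomial $\phi - \xi(P(z))\psi$.
  If $P(z)=O$ then either $Q=O$, or $\xi(Q)$ is a root of~$\psi$. Together
  with the Weierstrass equation, these conditions define a finite scheme
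  of degree at most $2\nu^2\#Z$. We pass to the underlying $k$-set, and
  take the subset where $\nu Q = P(z)$.
\end{proof}

\begin{Lemma}\label{section}
  We can compute a non-empty $k$-set $D \subset C$ with $\#D \le n$.
\end{Lemma}

\begin{proof}
  Let $j$ be the largest integer such that $x_1,\ldots,x_{j-1}$ have a
  common zero on~$C$. Then $2 \le j \le n$, and we can find $j$ by
  Lemma~\ref{pencil} with $m=3$. Let $V$ be the span of these coordinates,
  and $B$ their scheme of common zeros. It has degree at most~$n$, and
  $x_j$ vanishes nowhere on it. So for $m=3$ and~$6$, division by~$x_j^m$
  identifies $S_m/VS_{m-1}$ with the algebra of~$B$. The two descriptions
  are related by multiplication by~$x_j^3$. The map
  $S_3 \times S_3 \to S_6$ therefore gives structure constants, and the
  coordinate $x_i/x_j$ is represented by $x_ix_j^2 \in S_3$. We take $D$
  to be the $k$-set underlying~$B$.
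\end{proof}

\begin{Lemma}\label{orbit}
  Let $\nu = \#D$. Then we can compute the $k$-set
  \[ \Phi = \Bigl\{ u \in C : \sum_{v' \in D} d(u,v') = O \Bigr\}, \]
  and it is an orbit of $E[\nu](\kbar)$.
\end{Lemma}

\begin{proof}
  For $v \in D$ put $\Sigma(v) = \sum_{v' \in D} d(v',v)$. For any
  $Q \in E(\kbar)$ we have
  \[ \sum_{v' \in D} d(v+Q,v') = \nu Q - \Sigma(v). \]
  So $\Phi$ is an orbit of~$E[\nu](\kbar)$, and is the image of
  $\{(v,Q) \in D \times E : \nu Q = \Sigma(v)\}$ under
  $(v,Q) \mapsto v+Q$. By Lemmas \ref{jacobian} and~\ref{divide}, it is
  enough to show that $\Sigma$ has cost polynomial in~$n$.

  Given $v$, let $D_v \subset E \setminus \{O\}$ consist of the $\nu-1$
  distinct points $d(v',v)$ with $v' \in D$ and $v' \ne v$. Running the
  algorithm for~$d$ in $\oh(D) \otimes \kbar$, we obtain the algebra
  of~$D_v$ and its elements $\xi$ and~$\eta$. By linear algebra we find a
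  non-zero $h \in H^0(E,\oh(\nu O)) \otimes \kbar$ vanishing on~$D_v$.
  Then
  \[ \divv(h) = D_v + (P) - \nu (O), \qquad\text{where } P = -\Sigma(v). \]
  If $h$ has a pole of order less than~$\nu$, then $P=O$. Otherwise the
  scheme of zeros of~$h$ is $D_v + (P)$. To compute its algebra, we take
  the quotient of the affine coordinate ring of~$E$ by the norm of~$h$
  in~$\kbar[\xi]$. This has dimension~$2\nu$, and we then factor out the
  ideal generated by~$h$. The trace of a function on the resulting algebra
  is the sum of its values, counted with multiplicity. So we get $\xi(P)$
  and~$\eta(P)$ by taking the traces of $\xi$ and~$\eta$, and subtracting
  their traces on the algebra of~$D_v$.
\end{proof}

We can now prove Theorem~\ref{genusone}. We apply Theorem~\ref{abelian}
with $A=E$, $X=C$, and $\nu$ in place of~$n$. The three items of data are
provided by Lemmas \ref{orbit}, \ref{jacobian} and~\ref{divide}
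respectively, together with the chord and tangent formulae. We obtain a
point $v \in C(k)$, and $d(\,\cdot\,,v) : C \to E$ is the required
isomorphism.


\section{From Existence Theorems to Algorithms}\label{families}

By a {\em family} we mean a morphism $\cX \to S$ of separated schemes of
finite type over~$\Z$. We fix finite affine covers and equations for the
charts, so that a point over a field is given by a chart and a tuple of
coordinates. We call the family {\em soluble} if there is a deterministic
algorithm that, given any finite field $k = \F_q$ and any $s \in S(k)$,
finds a point of~$\cX_s(k)$ in time polynomial in~$\log q$. The algorithm
and the polynomial may depend on the family. The choice of charts does not
matter, since a change of chart has bounded cost.

\begin{Definition}
  A field $K$ is {\em of Lang type} if it is perfect, every finite Galois
  extension of~$K$ is cyclic, and every torsor under an abelian variety
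  over~$K$ has a $K$-point.
\end{Definition}

\begin{Theorem}\label{transfer}
  Let $\cX \to S$ be a family. If $\cX(K) \to S(K)$ is surjective for every
  field $K$ of Lang type, then the family is soluble.
\end{Theorem}

The proof uses an ultraproduct of finite fields, in the manner of
Ax~\cite{Ax}. The results of Sections \ref{cyclic} and~\ref{doubling}
enter through the following lemma.

\begin{Lemma}\label{closed}
  Let $K$ be a field such that every soluble family is surjective on
  $K$-points. Then $K$ is of Lang type.
\end{Lemma}

\begin{proof}
  For each prime~$p$, the $p$th power map on the affine line over~$\F_p$
  is soluble, since $b \in \F_q$ has $p$th root~$b^{q/p}$. So $K$ is
  perfect.

  Let $K'/K$ be a finite Galois extension with group~$G$. There is a
  finitely generated subring $R \subset K$, and a $G$-Galois
  $R$-algebra~$R'$ that is free as an $R$-module, with
  $R' \otimes_R K = K'$. Consider the family
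  \[ \coprod_H \Spec \bigl((R')^H\bigr) \ra \Spec R , \]
  where $H$ runs over the cyclic subgroups of~$G$. For any homomorphism
  $R \to k$, the algebra $R' \otimes_R k$ defines a $G$-torsor.
  Proposition~\ref{reduction} finds a cyclic subgroup~$H$ and an $H$-orbit
  defined over~$k$. The elements of~$(R')^H$ are constant on this orbit,
  and their values give a $k$-point of the fibre. So the family is
  soluble. By hypothesis there is then a $K$-algebra homomorphism from
  $(R')^H \otimes_R K = (K')^H$ to~$K$, for some cyclic~$H$. Therefore
  $G=H$.

  Finally, let $X$ be a torsor under an abelian variety $A \ne 0$
  over~$K$. Choose a point of~$X(\Kbar)$, with conjugates
  $v_1,\ldots,v_n$. The morphism
  \[ \pi : X \ra A, \qquad x \longmapsto \sum_{i=1}^n (x - v_i) \]
  is defined over~$K$, and satisfies $\pi(x+Q) = \pi(x) + nQ$. Over some
  finitely generated subring $R \subset K$, these objects extend to an
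  abelian scheme~$\cA$, a torsor~$\cX$ and a morphism $\pi : \cX \to \cA$
  satisfying the same identity. We check that Theorem~\ref{abelian}
  applies to the fibre over any $k$-point of~$\Spec R$, with $g$ and~$n$
  fixed and $T$ polynomial in~$\log q$. The group law and the action are
  given on charts by fixed formulae, and so have bounded cost, as do tests
  of equality. The morphisms $\pi$ and~$[n]$ are finite. Over each chart
  of~$\cA$ they are therefore given by a fixed finitely presented module
  with a multiplication table, and we compute their fibres by specialising
  these data. For $\Phi$ we take the $k$-set underlying~$\pi^{-1}(0)$. So
  $\cX \to \Spec R$ is soluble, and hence $X(K) \ne \emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
  Both solubility and surjectivity on points over a field can be checked
  over each chart of the base, and are unchanged if we replace the total
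  space by the disjoint union of its charts. So here and in
  Lemma~\ref{closed} we need only consider families of affine schemes. Up
  to isomorphism there are countably many of these. We list the soluble
  ones as $\cX_i \to S_i$ for $i = 1,2,\ldots$, and fix an algorithm for
  each.

  For $k$ a finite field and $s \in S(k)$, we define subsets
  $B_0(s) \subset B_1(s) \subset \cdots$ of~$k$. The set $B_0(s)$ consists
  of $0$, $1$ and the coordinates of~$s$. To form $B_j(s)$ we add to
  $B_{j-1}(s)$ the sums, differences, products and quotients of its
  elements. For each $i \le j$, we also add the coordinates of the outputs
  of the $i$th algorithm on all points of~$S_i(k)$ with coordinates
  in~$B_{j-1}(s)$. For fixed~$j$, the set $B_j(s)$ has bounded size and can
  be computed in time polynomial in~$\log q$. So it suffices to prove that
  there is an~$N$, independent of $k$ and~$s$, such that $\cX_s$ has a
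  point with coordinates in~$B_N(s)$. That point can then be found by
  search.

  Suppose there is no such~$N$. For each $N$ choose a finite field~$k_N$
  and a point $s_N \in S(k_N)$ for which the assertion fails. We fix a
  non-principal ultrafilter on the positive integers, and let `almost all'
  refer to it. In the ultraproduct of the~$k_N$, let $K$ be the set of
  classes of sequences $(b_N)$ for which there is a~$j$ with
  $b_N \in B_j(s_N)$ for almost all~$N$. By construction $K$ is a subfield,
  and the $s_N$ define a point of~$S(K)$.

  A point of~$S_i(K)$ is represented by points of~$S_i(k_N)$ with
  coordinates in~$B_j(s_N)$, for some $j \ge i$ and almost all~$N$. The
  $i$th algorithm lifts these to points with coordinates
  in~$B_{j+1}(s_N)$, and the lifts define a point of~$\cX_i(K)$. So $K$ is
  of Lang type, by Lemma~\ref{closed}. By hypothesis our point of~$S(K)$
  then lifts to~$\cX(K)$. This means that, for some~$j$ and almost
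  all~$N$, the fibre over~$s_N$ has a point with coordinates
  in~$B_j(s_N)$. Taking such an $N$ with $N \ge j$ contradicts the choice
  of~$s_N$.
\end{proof}

The proof shows that an algorithm exists for each family, but gives no
bound on the number~$N$. Theorems \ref{abelian} and~\ref{genusone} do not
depend on it.


\section{Homogeneous Spaces and Cubic Forms}\label{apps}

\begin{Theorem}\label{applications}
  The following families $\cX \to S$ are soluble.
  \begin{enumerate}\addtolength{\itemsep}{1mm}
    \item Any family with non-empty fibres, on which a smooth $S$-group
          scheme of finite type with connected fibres acts, transitively
          on the points of each geometric fibre.
    \item The family of zero loci in~$\PP^3$ of all cubic forms in four
          variables.
    \item Any smooth projective family of geometrically rational surfaces.
    \item The family of effective divisors of degree~$m$ on the fibres of
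          $\cC \to S$, where $\cC \to S$ is a smooth projective family of
          geometrically connected curves of genus~$g$, and $m \ge g$.
  \end{enumerate}
\end{Theorem}

Part~(1) is Lang's theorem. The groups need not be linear or commutative,
and the stabilisers need not be connected. Part~(2) gives a non-trivial
zero of any cubic form in four or more variables, since we may set the
other variables equal to zero. Taking $m=g+1$ and $m=g$ in part~(4) and
subtracting, we obtain a divisor of degree one.

By Theorem~\ref{transfer}, we have only to show that the varieties in
question have points over every field $K$ of Lang type. We begin with two
properties of these fields.

\begin{Lemma}\label{dimone}
  A field $K$ of Lang type has cohomological dimension at most~$1$. In
  particular its Brauer group is trivial.
\end{Lemma}

\begin{proof}
  The absolute Galois group is procyclic, so each of its Sylow subgroups is
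  finite or isomorphic to~$\Z_\ell$. If one of them were finite and
  non-trivial, then $K$ could be ordered, by the Artin--Schreier theorem.
  The smooth projective model of $y^2 = -x^4-1$ would then be a genus one
  curve with no $K$-point. So every non-trivial Sylow subgroup is
  isomorphic to~$\Z_\ell$, which has cohomological dimension~$1$. The last
  statement follows since $K$ is perfect; see
  \cite[Section~II.3.1]{Serre}.
\end{proof}

\begin{Lemma}\label{singular}
  Over a field $K$ of Lang type, every geometrically integral projective
  curve of arithmetic genus one has a $K$-point.
\end{Lemma}

\begin{proof}
  If the curve is smooth then it is a torsor under its Jacobian. Otherwise
  it has exactly one singular point over~$\Kbar$, and this point is
  rational because $K$ is perfect.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{applications}]
  Let $K$ be of Lang type, and let $X$ be the fibre over a point of~$S(K)$.

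  (1) We give $X$ its reduced structure, so that it is a homogeneous space
  under a smooth connected $K$-group~$G$. We use two theorems about
  perfect fields of cohomological dimension at most~$1$. By Springer's
  theorem \cite[Section~III.2.4, Theorem~3]{Serre}, every homogeneous space
  under an algebraic group receives an equivariant morphism from a torsor
  under that group. By Steinberg's theorem
  \cite[Section~III.2.3, Theorem~$1'$]{Serre}, every torsor under a smooth
  connected linear group has a rational point. By the first theorem we may
  assume that $X$ is a torsor under~$G$. Chevalley's structure theorem
  gives a smooth connected linear normal subgroup $G_0 \subset G$ such that
  $G/G_0$ is an abelian variety. Then $X/G_0$ is a torsor under~$G/G_0$,
  and so has a $K$-point. The fibre of~$X$ over this point is a torsor
  under~$G_0$, and has a $K$-point by the second theorem.

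  (2) If $K$ is finite we use Chevalley's theorem on forms of degree less
  than the number of variables. So suppose that $K$ is infinite and that
  the form is non-zero. If it is reducible over~$\Kbar$, then $X$ contains
  a plane with at most three Galois conjugates. Their intersection is a
  non-empty linear subspace of~$\PP^3$ defined over~$K$, and so has a
  $K$-point. Otherwise $X$ is geometrically integral. By Bertini's theorem
  \cite[Th\'eor\`eme~6.3]{Jouanolou} it has a geometrically integral plane
  section over~$K$, and we apply Lemma~\ref{singular}.

  (3) If $K$ is finite then $\#X(K) \equiv 1 \pmod{\#K}$, by a theorem of
  Weil; see \cite[Section~27]{Manin}. Suppose that $K$ is infinite. Having
  a rational point is a birational invariant of smooth projective
  varieties, by the Lang--Nishimura lemma. So by the classification
  in~\cite{Iskovskikh} we may assume that $X$ is a conic bundle over a
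  conic, or a del Pezzo surface. Every conic over~$K$ has a $K$-point. This
  follows from Lemma~\ref{dimone} for smooth conics, and holds for singular
  conics because $K$ is perfect. This settles the first case. On a del
  Pezzo surface the general anticanonical curve is geometrically integral
  \cite[Section~III.3.2]{Kollar}. It has arithmetic genus one by
  adjunction. Since $K$ is infinite we can choose such a curve over~$K$,
  and Lemma~\ref{singular} applies.

  (4) The variety of divisor classes of degree~$m$ on the curve is a torsor
  under its Jacobian, and so has a $K$-point. Since the Brauer group of~$K$
  is trivial, this class comes from a line bundle over~$K$. By
  Riemann--Roch its space of sections has dimension at least
  $m-g+1 \ge 1$, and a non-zero section gives the required divisor.
\end{proof}


\end{document}
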